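\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\SD}{{\mathsf D}}
\newcommand{\SE}{{\mathsf E}}
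\newcommand{\SH}{{\mathsf H}}
\newcommand{\SR}{{\mathsf R}}
\newcommand{\SV}{{\mathsf V}}
\newcommand{\SX}{{\mathsf X}}
\newcommand{\spp}{{\mathsf p}}
\newcommand{\sq}{{\mathsf q}}

\begin{document}
\title{R-operators, local S-matrices and the spectrum of Toda field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The space of states of conformal Toda theory is expected to be a direct integral of products of Fock modules over a Weyl chamber. So far this has been proved only in rank one.

We prove it for all simply laced Lie algebras and couplings $b^2<\frac12$. The screening charges are realized as positive self-adjoint operators, and the theory is constructed in real time from R-operators of the modular double. We show that its wave operator is unitary and intertwines the conformal symmetries. Asymptotic completeness is also proved for the equal-time Hamiltonian defined by Gaussian multiplicative chaos.
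\end{abstract}
\maketitle

\section{Introduction}

Toda theories are the basic examples of two-dimensional conformal field theories with continuous spectrum. To a simple Lie algebra $\fg$ one associates a field with values in the Cartan subalgebra, which interacts through one exponential potential for each simple root. The case $\fg=\mathfrak{sl}_2$ is Liouville theory.

The first thing one needs to know about such a theory is its space of states. The potentials drive the zero mode of the field into a Weyl chamber $\CC$, and deep inside the chamber the field is free. One therefore expects the space of states to be
\begin{equation}\label{conj}
\CH_-\;=\;\int_{\CC}^{\oplus}dP\;\CF_P\ot\CF_P ,
\end{equation}
where $\CF_P$ is the Fock module with momentum $P$. This expectation underlies the conformal bootstrap for Toda theory, see e.g. \cite{FL}.

For Liouville theory, \eqref{conj} was derived by operator methods, as reviewed in \cite{T}, and proved by Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV}. In higher rank the Euclidean correlation functions have been constructed \cite{CRV} and the reflection coefficients computed \cite{C}, but to our knowledge \eqref{conj} has remained open. The potentials do not decay along the walls of $\CC$, so one has to exclude states that travel along a wall while interacting with infinitely many oscillators. Completeness theorems were available for finitely many degrees of freedom: for the Toda chain \cite{Wa}, and for its $q$-deformation in type $A$ \cite{K,SS}.

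Our starting point is the work of Bytsko and Teschner \cite{BT} on the modular double of $U_q(\mathfrak{sl}(2,\BR))$. They use the fact that a sum of two positive $q^2$-commuting operators is conjugate to either summand by a quantum dilogarithm. This gives control over nonpolynomial functions of such sums, and in particular over the R-operator. Screening charges of adjacent intervals are operators of this kind, as Teschner observed \cite{T}. Once they are defined as self-adjoint operators, the method of \cite{BT} allows us to reduce an arbitrarily fine light-cone lattice to one of bounded size. This reduction is used three times. It gives the continuum limit of the lattice R-operators, which is the S-matrix of the Toda interaction in a space-time rectangle. It turns the spectral problem into one with finitely many degrees of freedom. Finally, it yields a positive operator that decreases under the time evolution, which is the estimate needed for completeness.

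Light-cone lattice models of this type go back to \cite{KR,FKV,FK}, and their relation to screening charges to \cite{FF,RT}. The moves and product formulas for R-operators that we use are known from \cite{KV,I}. The last step of our proof follows the positive commutator method of Kato and Lavine \cite{Ka,L}, combined with the method of images. That step also applies to the higher rank analogue of the Hamiltonian of \cite{GKRV}.

Throughout the paper $\fg$ is simply laced, $0<b^2<\frac12$ and $Q=b+b^{-1}$. We do not treat other couplings, and we do not compute structure constants.

\section{Definitions and main results}

\subsection{The chiral free field}
Let $\fh\simeq\BR^r$ be spanned by the simple roots $\al_i$, with $(\al_i,\al_i)=2$. Let $\rho$ be the Weyl vector, $N$ the number of positive roots, and $\CC=\{P:(\al_i,P)<0\text{ for all }i\}$. Commutation relations with scalar right hand side are always meant in Weyl form.

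The chiral field $\varphi(u)=\sq+\frac{u}{2\pi}\spp+\varphi^{\rm osc}(u)$, $u\in\BR$, acts on $\CK=L^2(\fh)\ot\CF=\int_\fh^\oplus dP\,\CF_P$. Writing $\spp_\al=(\al,\spp)$ etc., we normalize it by
\[
[\spp_\al,\sq_\beta]=\frac{(\al,\beta)}{2\pi i},\qquad
\bra\varphi^{\rm osc}_\al(u)\varphi^{\rm osc}_\beta(u')\ket=-\frac{(\al,\beta)}{4\pi^2}\log\big(1-e^{-i(u-u')}\big).
\]
Then $[\varphi_\al(u),\varphi_\beta(u')]=\frac{(\al,\beta)}{4\pi i}\,{\rm sgn}(u-u')$ for $|u-u'|<2\pi$.

We shall use the following standard facts \cite{Se,BS}. For smooth $f:\BR\to\fh$ with periodic derivative, the shift $\varphi\mapsto\varphi+f$ is implemented by a Weyl operator $W(f)$, and these operators act irreducibly. The universal cover of ${\rm Diff}_+(S^1)$ has a projective unitary representation $U$ with
\[
U(\ga)\varphi(u)U(\ga)^*=\varphi(\ga(u))+\tfrac{Q}{2\pi}\,\rho\,\log\ga'(u).
\]
It has central charge $r+12Q^2\rho^2$, and lowest weight $\frac12(P^2+Q^2\rho^2)$ on $\CF_P$.

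Intervals will have length less than $2\pi$. We write $I<I'$ if $I$ lies to the left of $I'$ and both fit into one period. Let $\CB(I)$ be the von Neumann algebra generated by the $e^{i\varphi(h)}$, $h\in C_c^\infty(I,\fh)$. The operators with $\int h=0$ generate the current algebra $\CA(I)$, and $\CB(I)$ is its crossed product by $\fh$. Hence $\CA(I)$ is the commutant of $\spp$ in $\CB(I)$. By Haag duality for the currents, $\CB(I)'$ is generated by the $W(f)$ with $f|_I=0$. A self-adjoint operator $y$ has \emph{degree} $\al$ if $[\spp_\beta,y]=(\al,\beta)/2\pi i$ for all $\beta$.

\subsection{Screening charges}
Let $\xi_0=e^{-P^2}\ot|0\ket$, and let $\CD$ be the span of the vectors $W(f)U(\ga)\xi_0$. The vertex operator
\[
V_i(u)=e^{2\pi b(\al_i,\,\sq+u\spp/2\pi)}\,:\!e^{2\pi b(\al_i,\,\varphi^{\rm osc}(u))}\!:
\]
is a sesquilinear form on $\CD$. It is positive, being a limit of positive multiples of $e^{2\pi b\varphi(h)}$ for $h\to\al_i\delta_u$. Its conformal weight is $bQ-b^2=1$, so that
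\begin{equation}\label{Vcov}
\begin{aligned}
W(f)V_i(u)W(f)^*&=e^{2\pi b(\al_i,f(u))}V_i(u),\\
U(\ga)V_i(u)U(\ga)^*&=\ga'(u)V_i(\ga(u)).
\end{aligned}
\end{equation}

\begin{propn}\label{scr}
The integral $\int_IV_i(u)du$ is an operator on $\CD$. It has a positive injective self-adjoint extension $\SE_i(I)=e^{2\pi b\ell_i(I)}$ with the following properties.

(i) $\ell_i(I)$ is affiliated with $\CB(I)$ and has degree $\al_i$.

(ii) $U(\ga)\SE_i(I)U(\ga)^*=\SE_i(\ga I)$.

(iii) If a point divides $I$ into $I_1$ and $I_2$, then $\SE_i(I)$ is the form sum of $\SE_i(I_1)$ and $\SE_i(I_2)$.
\end{propn}

In analogy with the Feigin-Frenkel description of W-algebras \cite{FF}, we define the chiral algebra $\CW(I)$ as the commutant of $\SE_1(I),\dots,\SE_r(I)$ in $\CA(I)$. It contains $U(\ga)$ for all $\ga$ supported in $I$.

\subsection{The R-operator of a rectangle}
We use the quantum dilogarithm
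\begin{equation}\label{gdef}
g(x)=\exp\int_{\BR+i0}\frac{e^{-2ixs}}{4\sinh(bs)\sinh(s/b)}\frac{ds}{s},
\end{equation}
which corresponds to $g_b(e^{2\pi bx})$ of \cite{BT}. It has modulus one on $\BR$.

\begin{defn}
A \emph{word} $t$ is a family of self-adjoint operators $t_1,\dots,t_m$, called letters, with colours $i_k\in\{1,\dots,r\}$, such that
\[
[t_l,t_k]=\frac{(\al_{i_k},\al_{i_l})}{4\pi i}\qquad\text{for }k<l.
\]
Its charges $\SE_i(t)=e^{2\pi b\ell_i(t)}$ are the form sums of the $e^{2\pi bt_k}$ with $i_k=i$. For two words $t$ and $\bar t$ put
\[
\SR(t,\bar t)=\prod g(x_{kl}),\qquad x_{kl}=t_k\ot1+1\ot\bar t_l .
\]
The product runs over the pairs of letters of equal colour, and $(k,l)$ stands to the left of $(k',l')$ whenever $k\le k'$ and $l\le l'$.
\end{defn}
Factors whose order is not prescribed by this rule commute.

Cut $I$ into $rn$ equal pieces $I_1<\dots<I_{rn}$ and put $i_k\equiv k \pmod r$. By Lemma \ref{deg} below, the operators $\ell_{i_k}(I_k)+(2\pi b)^{-1}\log r$ form a word $t^{(n)}(I)$. The two-dimensional free field is $\varphi(u)\ot1+1\ot\varphi(v)$, where $u,v$ are light-cone coordinates. Its algebra $\CB(O)$ in a rectangle $O=I\times J$ is generated by the $e^{i\varphi(h)}\ot e^{i\varphi(\bar h)}$ with $h,\bar h$ supported in $I,J$ and $\int h=\int\bar h$.

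\begin{thm}\label{T1}
The operators $\SR(t^{(n)}(I),t^{(n)}(J))$ converge strongly to a unitary operator $\SR(O)\in\CB(O)$ with the following properties.

(i) If a point divides $I$ into $I_1<I_2$, then $\SR(I\times J)=\SR(I_1\times J)\,\SR(I_2\times J)$. The same holds for $J$.

(ii) $U(\ga)\ot U(\bar\ga)$ conjugates $\SR(I\times J)$ to $\SR(\ga I\times\bar\ga J)$.

(iii) $\SR(O)$ commutes with $\CW(I)\ot\CW(J)$.

(iv) Let $\SX_i=\SE_i(I)\ot\SE_i(J)$ and $\kappa=(2\sin\pi b^2)^{-1}$. For product vectors $\psi,\psi'\in\CD\ot\CD$,
\[
\Big|\Big\bra\psi',\Big(\SR(O)-1-i\kappa\sum_j\SX_j\Big)\psi\Big\ket\Big|\le C\sum_{j,j'}\|\SX_{j'}\psi'\|\,\|\SX_j\psi\| ,
\]
where $C$ depends only on $\fg$ and $b$.
\end{thm}

Property (i) is Bogoliubov's causal factorization. Together with (iv) it identifies $\SR(O)^*$ as a local S-matrix for the Toda interaction $\kappa\sum_i\int_OV_i(u)\ot V_i(v)\,du\,dv$. A shift of $\sq$ replaces $\kappa$ by arbitrary positive couplings.

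\begin{rem}
For $r=1$ no limit is needed, and $\SR(O)=g_b(\SE(I)\ot\SE(J))$. This has the form of the R-operator of \cite{BT} without its Cartan factors.
\end{rem}

\subsection{The spectrum}
We now pass to the cylinder $(u,v)\sim(u+2\pi,v-2\pi)$. The free field is periodic on the fibre
\[
\CH=\int_\fh^\oplus dP\;\CF_P\ot\CF_P
\]
of $\CK\ot\CK$ where $\spp\ot1-1\ot\spp$ vanishes. The fibres are equivalent representations of the generators of $\CB(O)$, the equivalences being operators $W(f)\ot1$ with $f|_I=0$. So $\CB(O)$ acts normally on each fibre, and the action depends strongly continuously on the fibre. Identities between such operators therefore descend to $\CH$. There $\SR(O)$ depends only on the image of $O$ in the cylinder, since this is true of the $x_{kl}$.

A \emph{staircase} is a closed curve which winds once around the cylinder and consists of finitely many segments, on each of which either $u$ increases at fixed $v$ or $v$ decreases at fixed $u$. If $\Si'$ lies in the future of $\Si$, cut the region between them by a rectangular grid. Let $\SR(\Si,\Si')$ be the product of the $\SR(O)$ over the cells, earlier cells to the left. It is independent of all choices, by Theorem \ref{T1}(i) and the locality of the free field. The rule $\SR(\Si,\Si')\SR(\Si',\Si'')=\SR(\Si,\Si'')$ extends it to all pairs.

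In Toda theory with canonical initial data on $\Si$, a conformal transformation $\Gamma=(\ga,\bar\ga)$ is thus represented on $\CH$ by
\[
U_\Si(\Gamma)=\SR(\Si,\Gamma\Si)\,U_0(\Gamma),\qquad U_0(\Gamma)=U(\ga)\ot U(\bar\ga).
\]
We regard the space $\CH_-$ of \eqref{conj} as a subspace of $\CH$.

\begin{thm}\label{T2}
(i) The wave operator
\[
\Omega_\Si=\lim_{n\to\infty}\SR\big(\Si,\Si'+(2\pi n,0)\big)
\]
exists as a strong limit on $\CH_-$ and does not depend on $\Si'$. It is a unitary operator from $\CH_-$ \emph{onto} $\CH$.

(ii) We have $U_\Si(\Gamma)\,\Omega_\Si=\Omega_\Si\,U_0(\Gamma)$. If $\Si$ contains a segment $I\times\{v\}$, then $\Omega_\Si$ also intertwines the actions of $\CW(I)\ot1$, and similarly for the other chirality.
\end{thm}

\begin{rem}
For $\Si$ containing the past boundary of $O$, the algebra $\Omega_\Si^*\CB(O)\Omega_\Si$ does not depend on $\Si$, since two choices differ by cells spacelike to $O$. These are the local algebras of the interacting field on $\CH_-$. They commute for spacelike rectangles, whose past boundaries lie on a common staircase.
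\end{rem}

\subsection{The equal-time Hamiltonian}
One can also write $\CH=L^2(\fh)\ot L^2(\mathbb P)$, where $\mathbb P$ is the law of the oscillator part of the field on the circle $u+v=0$. The free Hamiltonian is $\SH_0=\spp^2+\mathsf N$. The level operator $\mathsf N$ has compact resolvent, and its eigenvectors are Hermite polynomials. Let $M_i$ be the total mass of the Gaussian multiplicative chaos of the component of this field along $2\pi b\al_i$, whose covariance is $-4b^2\log|e^{iu}-e^{iu'}|$. For $b^2<\frac12$, $M_i$ has all negative moments and a moment of order greater than one \cite{RV}. For $\mu>0$ define the form sum
\[
\SH=\SH_0+\sum_i\SV_i,\qquad \SV_i=\mu\,e^{2\pi b(\al_i,\sq)}M_i .
\]
For $r=1$ this is, up to a constant, the Hamiltonian of \cite{GKRV} with $\gamma=2b$.

\begin{thm}\label{T3}
For $s\to\infty$ the operators $e^{is\SH}e^{-is\SH_0}$ converge strongly on $\CH_-$ to a unitary operator from $\CH_-$ onto $\CH$. In particular $\SH$ is unitarily equivalent to the restriction of $\SH_0$ to $\CH_-$.
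\end{thm}

\begin{rem}
It follows that $\SH$ is unitarily equivalent to the generator of time translations in $U_\Si$, up to an additive constant. We do not prove that the two constructions give the same local fields.
\end{rem}

\section{Preliminaries and auxiliary results}

\subsection{Special functions}
The function $g$ has no zeros or poles for $|{\rm Im}\,x|<Q/2$. It satisfies $g(x-\frac{ib}2)=(1+e^{2\pi bx})g(x+\frac{ib}2)$, and $g(x)g(-x)$ is a constant multiple of $e^{\pi ix^2}$, see \cite{FKV}. Its asymptotics give
\begin{equation}\label{strip}
|g(x+is)|^{-1}\asymp1+e^{2\pi xs}\qquad(x\in\BR,\ 0\le s\le b).
\end{equation}
Moving the contour in \eqref{gdef} upwards and using $b^{-2}>2$, we find for $X=e^{2\pi bx}$
\begin{equation}\label{gexp}
|g(x)-1|\le C\omega(x),\qquad|g(x)-1-i\kappa X|\le CX^2,\qquad\omega(x):=\min(1,X).
\end{equation}

Put $\vt=(2\pi i)^{-1}g'/g$. By \eqref{gdef}, $\vt''$ is the convolution of the two probability densities $\frac{\pi a}2\cosh^{-2}(\pi ax)$, $a=b^{\pm1}$. So $\vt$ is their convolution with $\max(x,0)$, and
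\begin{equation}\label{theta}
0<\vt'\le2\pi b\,\vt,\qquad\omega\le C\vt .
\end{equation}
All derivatives of $g$ are polynomially bounded. Hence $g(y)$ preserves the Schwartz space if $y$ is linear in positions and momenta.

\subsection{Operator algebraic preliminaries}
For $[p,x]=(2\pi i)^{-1}$ define $x\oplus p$ by requiring $e^{2\pi b(x\oplus p)}$ to be the form sum of $e^{2\pi bx}$ and $e^{2\pi bp}$.

\begin{lem}\label{sum}
(i) $x\oplus p=g(p-x)\,x\,g(p-x)^*=g(x-p)^*\,p\,g(x-p)$.

(ii) $g(x)g(p)=g(x\oplus p)$.

(iii) $\|e^{2\pi bx}\xi\|$ and $\|e^{2\pi bp}\xi\|$ are at most $\|e^{2\pi b(x\oplus p)}\xi\|$.
\end{lem}
\begin{proof}
For the self-adjoint operator defined by the right hand sides of (i), these identities are Lemma 6 and Appendix B of \cite{BT}, see also \cite{W}. We check that it agrees with the form sum. Realize $y=p-x$ by multiplication. Then $e^{\pi bx}$ is the shift of $y$ by $ib/2$, with domain the Hardy space $H^2$ of the strip, and $p=e^{\pi iy^2}xe^{-\pi iy^2}$. By \eqref{strip} we have $gH^2=H^2\cap e^{\pi iy^2}H^2$. On this space both forms equal $\int(1+e^{2\pi by})|\xi(y+\frac{ib}2)|^2dy$.

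In the same way $e^{2\pi b(x\oplus p)}\xi(y)=(1+e^{\pi ib^2}e^{2\pi by})\xi(y+ib)$, the two terms being $e^{2\pi bx}\xi$ and $e^{2\pi bp}\xi$. Part (iii) follows from $\cos\pi b^2>0$.
\end{proof}

Applying (ii) to the rows or to the columns of the product gives
\begin{equation}\label{rows}
\SR(t,\bar t)=\prod_lg\big(\ell_{j_l}(t)+\bar t_l\big)=\prod_kg\big(t_k+\ell_{i_k}(\bar t)\big),
\end{equation}
where $j_l$ is the colour of $\bar t_l$. Thus \emph{$\SR(t,\bar t)$ depends only on the charges of the two words.}

We assign the degree $\al_{i_k}$ to $t_k$ and extend this linearly. Linear combinations of degree zero are called neutral.

\begin{lem}\label{red}
Let $t$ be a word, and fix a reduced expression for the Demazure product of its colours. There is a word $Yt'Y^*$ with this sequence of colours and with the same charges as $t$. Here $t'_k$ is a linear combination of the $t_l$ whose degree is the root of its colour, and $Y$ is a product of operators $g(y)$ with $y$ neutral. In particular the new word has at most $N$ letters.
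\end{lem}
\begin{proof}
By the theorem of Matsumoto and Tits it suffices to realize three moves. Neighbouring letters with orthogonal roots commute and can be exchanged. The move $(i,i)\to(i)$ is Lemma \ref{sum}(i), with $Y=g(t_2-t_1)$ and $t'=t_1$. For $(i,j,i)\to(j,i,j)$ put
\[
y=t_3-t_1,\qquad Y=g(y),\qquad t'=(t_2+y,\;t_1,\;t_2).
\]
Since $[y,t_1]=[t_2,y]=(2\pi i)^{-1}$, the triple $t'$ is a word. Lemma \ref{sum}(i) gives $Yt_2'Y^*=t_1\oplus t_3$ and $Y(t_1'\oplus t_3')Y^*=t_2$. The commutator of any other letter with a combination of the letters involved depends only on the degree of that combination. So the other letters commute with $Y$ and keep the required relations.
\end{proof}

\begin{lem}\label{deg}
Let $y,y'$ be affiliated with $\CB(I),\CB(I')$ and have degrees $\al,\beta$. If $I<I'$, then $[y',y]=(\al,\beta)/4\pi i$.
\end{lem}
\begin{proof}
For $h$ supported in $I'$, the operator $e^{2\pi i\varphi(h)}$ acts on $\CB(I)$ as the constant shift by $\frac12\int h$. It therefore commutes with $e^{2\pi isy}$ up to a phase. This phase says that $e^{2\pi isy}$ acts on $\CB(I')$ as the constant shift by $-s\al/2$. Apply this to $y'$.
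\end{proof}

\subsection{Construction of the screening charges}
We now prove Proposition \ref{scr}. Put $V[f]=\int fV_i$ for $f\in L^\infty(I)$. The squared norm of $V[f]\xi_0$ is the integral of $\overline{f(u)}f(u')$ against a kernel of size $O(|u-u'|^{-2b^2})$, which is integrable. Together with \eqref{Vcov} this shows that $V[f]$ is an operator on $\CD$, and that
\begin{equation}\label{wstar}
f_n\to f\ \text{weakly-$*$ in }L^\infty(I)\quad\Longrightarrow\quad\|V[f_n]\xi-V[f]\xi\|\to0\quad(\xi\in\CD).
\end{equation}
For $\chi\in\CK$ define
\begin{equation}\label{form}
\fe_I(\chi)=\sup\sum_a\Big(2\,{\rm Re}\bra\chi,V[1_{J_a}]\xi_a\ket-\bra\xi_a,V[1_{J_a}]\xi_a\ket\Big),
\end{equation}
where the supremum runs over the finite partitions of $I$ into intervals $J_a$ and over $\xi_a\in\CD$. For a fixed partition this is a sum of closed quadratic forms, those of the Krein-von Neumann extensions \cite{AN}. The sum increases under refinement. So $\fe_I$ is a closed quadratic form, and it is additive in $I$. Shifting all $\xi_a$ by $\xi\in\CD$ gives
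\[
\fe_I(\chi+\xi)=\fe_I(\chi)+2\,{\rm Re}\bra\chi,V[1_I]\xi\ket+\bra\xi,V[1_I]\xi\ket .
\]
Hence the associated self-adjoint operator $\SE_i(I)$ extends $V[1_I]$.

By \eqref{form} and \eqref{wstar}, its kernel is the orthogonal complement of all $V[f]\CD$. This space is invariant under the Weyl operators and is not all of $\CK$, so it is zero. Finally $\CD$ is invariant under $U(\ga)$ and $W(f)$. So \eqref{Vcov} gives (ii), and shows that $W(f)$ shifts $\ell_i(I)$ by $(\al_i,f)$ if $f$ is constant on $I$. This gives (i). \qed

\begin{lem}\label{mosco}
$\ell_i(t^{(n)}(I))\to\ell_i(I)$ in the strong resolvent sense.
\end{lem}
\begin{proof}
Fix $i$. For $c=1,\dots,r$ let $\fe_{n,c}=r\sum_{k\equiv c}\fe_{I_k}$, so that $\fe_{n,i}$ is the form of $\SE_i(t^{(n)}(I))$. The functions $f_{n}=r\sum_{k\equiv c}1_{I_k}$ tend weakly-$*$ to $1$. The form $\fe_{n,c}$ dominates each sum in \eqref{form} with $1_{J_a}$ replaced by $f_n1_{J_a}$. By \eqref{wstar},
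\[
\liminf\fe_{n,c}(\chi_n)\ge\fe_I(\chi)\qquad\text{whenever }\chi_n\to\chi\text{ weakly}.
\]
The average of $\fe_{n,c}(\chi)$ over $c$ equals $\fe_I(\chi)$. Hence $\fe_{n,c}(\chi)\to\fe_I(\chi)$ for every $c$. These two statements are Mosco convergence, which implies strong resolvent convergence \cite{M}. The limit is injective, so the logarithms converge too.
\end{proof}

\subsection{Scattering on a finite lattice}
Consider formal letters $t_k,\bar t_l$ with the relations of two commuting words, and a momentum $\spp$ for which $t_k$ has degree $\al_{i_k}$ and $\bar t_l$ has degree zero. Let $\Lambda$ be the real span of the $x_{kl}$ and the components of $\spp$.

\begin{propn}\label{fin}
Suppose that $\bar t$ contains all colours, and that $t$ consists of $N+1$ consecutive pieces each containing all colours. In any strongly continuous Weyl representation of $\Lambda$ put
\[
\SD_0=e^{-\pi i\spp^2},\qquad\SD=\SD_0\,\SR(t,\bar t)^* .
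\]
Then $\SD^{-n}\SD_0^n$ converges strongly on the range of $1_\CC(\spp)$, and $\SD_0^{-n}\SD^n$ converges strongly on the whole space to the inverse of this limit. Moreover $\SD_0^{-n}g(x_{kl})\SD_0^n\to1$ on the range of $1_\CC(\spp)$.
\end{propn}
\begin{proof}
By direct integral decomposition we may assume irreducibility. The space is then $L^2(\fh)\ot L^2(\BR^d)$, with $\spp$ the momentum and $\sq$ the position in the first factor. Put $\sq_i=(\al_i,\sq)$. Write $\SR=g(x_1)\cdots g(x_M)$, ordering the factors first by $k$. If $x_j$ has colour $i$, then $x_j-\sq_i$ is an affine function of $\spp$ and of the canonical variables of $L^2(\BR^d)$. For a Schwartz function $\psi$ put
\[
\psi_n=\SD^n\psi,\qquad\psi_{n,j}=g(x_{j-1})^*\cdots g(x_1)^*\psi_n .
\]

\emph{Step 1: the total force is finite.} We claim that
\begin{equation}\label{force}
\sum_{n\ge0}\sum_j\bra\psi_{n,j},\vt(x_j)\psi_{n,j}\ket<\infty .
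\end{equation}
Let $\SR_s$ be obtained from $\SR$ by adding $s\in\BR$ to the last letter $t_m$. The preceding letters contain $N$ complete pieces, so their Demazure product is the longest element. By Lemma \ref{red} we can reduce them to a word $Yt'Y^*$ whose last letter $t'_N$ has the colour of $t_m$. Then we merge these two letters. With $y=t_m-t_N'$, equation \eqref{rows} gives
\begin{equation}\label{Rs}
\SR_s=Y\,g(y+s)\,\SR(t',\bar t)\,g(y+s)^*\,Y^* .
\end{equation}
This identity involves only elements of $\Lambda$. We derived it for representations of all the letters, hence for almost every central character of $\Lambda$. A change of central character adds constants to the arguments of $g$, so \eqref{Rs} holds in every representation by continuity.

Put $Z=Y\vt(y)Y^*\ge0$. It commutes with $\SD_0$, being built from neutral elements. Differentiating \eqref{Rs} at $s=0$ on the Schwartz space gives
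\[
(2\pi i)^{-1}(\partial_s\SR_s)\SR^*=Z-\SR Z\SR^*=Z-\SD^{-1}Z\SD .
\]
The expectation value of the left hand side in $\psi_n$ is the part of the $n$-th term of \eqref{force} that belongs to $t_m$. So the sum of these parts is at most $\bra\psi,Z\psi\ket$.

Conjugating $\SD$ by the product of the factors that belong to $t_1$ replaces $t$ by $(t_2,\dots,t_m,t_1+(\al_{i_1},\spp))$, which is again a word. In this way any letter can be made the last one, and it is still preceded by $N$ complete pieces. This proves \eqref{force}.

\emph{Step 2: compactness.} Let $y\in\Lambda$ commute with $\spp$, and let $|s|\le1$. We have $g(x_j)e^{isy}g(x_j)^*=g(x_j)g(x_j+cs)^*e^{isy}$ with a constant $c$. By \eqref{theta},
\[
|g(x)/g(x+cs)-1|\le C|s|\,\vt(x)^{1/2}\vt(x+cs)^{1/2}.
\]
Summing over all factors and using \eqref{force}, we get $|\bra\psi_n,e^{isy}\psi_n\ket-\bra\psi,e^{isy}\psi\ket|\le C|s|$ uniformly in $n$. So the distributions of $y$ in the states $\psi_n$ are tight. Apply this to $\spp$ and to the canonical variables of $L^2(\BR^d)$. For each $\epsilon>0$ we obtain a compact set $K\subset\fh$ and a projection $e$ of finite rank with
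\begin{equation}\label{tight}
\big\|\big(1-1_K(\spp)\ot e\big)\SD_0^{-n}\psi_n\big\|<\epsilon\qquad\text{for all }n.
\end{equation}

\emph{Step 3: convergence of $\SD_0^{-n}\psi_n$.} Let $G=e^{-\spp^2}$, let $\eta\in L^2(\BR^d)$ be a coherent state, and put $A=G\ot\bra\eta|$. If $x_j$ has colour $i$, then $e^{is\sq_i}Ae^{-isx_j}$ is a Gaussian in $\spp$ times a coherent state, and is entire in $s$. The same holds for $\SD_0A$. So $e^{\pi b\sq_i}Ae^{-\pi bx_j}$ and $e^{-\pi b\sq_i}\SD_0Ae^{\pi bx_j}$ are bounded. Splitting $\chi$ according to the sign of $x_j$, and using \eqref{gexp}, we find
\[
\|\omega(\sq_i)^{1/2}A\chi\|+\|e^{-\pi b\sq_i}\SD_0A(g(x_j)^*-1)\chi\|\le C\|\omega(x_j)^{1/2}\chi\| .
\]
The functions $u_n=A\psi_n$ satisfy
\[
u_{n+1}=\SD_0u_n+\sum_j\SD_0A(g(x_j)^*-1)\psi_{n,j}.
\]
By \eqref{force}, the norms of $\omega(x_j)^{1/2}\psi_{n,j}$ and of $\psi_{n,j}-\psi_n$ are square summable. Since every colour occurs, the hypotheses of Lemma \ref{images} in the Appendix hold. Thus $(G^2\ot\bra\eta|)\SD_0^{-n}\psi_n$ converges to a vector in the range of $1_\CC(\spp)$. Coherent states are total, so by \eqref{tight} the same is true of $\SD_0^{-n}\psi_n$.

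\emph{Step 4: the other limit.} Let $\chi$ be a Schwartz function with compact momentum support in $\CC$. The operator $x_j$ is conjugate to $\sq_i$ by a unitary that commutes with $\spp$ and preserves the Schwartz space. By non-stationary phase and \eqref{gexp}, $\|(g(x_j)-1)\SD_0^n\chi\|$ is therefore summable in $n$. This gives the remaining assertions.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{T1}: The continuum limit}
\begin{lem}\label{cont}
Let $t^{(n)}$ and $\bar t^{(m)}$ be words such that $\ell_i(t^{(n)})\to\ell_i$ and $\ell_i(\bar t^{(m)})\to\bar\ell_i$ in the strong resolvent sense. Then $\SR(t^{(n)},\bar t^{(m)})$ converges strongly for $n,m\to\infty$ to a unitary operator which depends only on the $\ell_i$ and $\bar\ell_i$.
\end{lem}
\begin{proof}
We show that the convergence in $n$ is uniform in $m$. By Lemma \ref{red} we may assume that $\bar t^{(m)}$ is reduced. There are finitely many reduced sequences of colours, so we may fix one, $j_1,\dots,j_L$. Put $\ell_i^{(n)}=\ell_i(t^{(n)})$. By \eqref{rows} we have to consider
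\[
g(\ell^{(n)}_{j_1}+\bar t_1^{(m)})\cdots g(\ell^{(n)}_{j_L}+\bar t_L^{(m)})\;\xi\ot\bar\xi .
\]
We claim that, up to an error which is arbitrarily small uniformly in $n$ and $m$, this vector equals
\begin{equation}\label{fourier}
\int d\nu(s)\;e^{is_1\ell^{(n)}_{j_1}}\cdots e^{is_L\ell^{(n)}_{j_L}}\xi\;\ot\;e^{is_1\bar t_1^{(m)}}\cdots e^{is_L\bar t_L^{(m)}}\bar\xi
\end{equation}
with a finite complex measure $\nu$ independent of $n$ and $m$.

Suppose that the factors to the right of the $l$-th one have been brought into this form, and fix $s$. The distributions of $\ell^{(n)}_{j_l}$ in the first vector are tight, since operators and vectors converge. The distributions of $\bar t_l^{(m)}$ in $\bar\xi$ are tight at $+\infty$, since
\[
\big(1+\epsilon e^{2\pi b\bar t_l^{(m)}}\big)^{-1}\ge\big(1+\epsilon\SE_{j_l}(\bar t^{(m)})\big)^{-1}.
\]
The Weyl operators in the second vector only shift these distributions by a constant. By dominated convergence, the part of the integral on which the argument of the $l$-th factor exceeds a large number is uniformly small. As $g(-\infty)=1$, we may then replace $g$ by $1+h$ with $h\in C_c^\infty(\BR)$. Fourier transformation of $h$ completes the induction.

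The integral \eqref{fourier} converges for $n\to\infty$ uniformly in $m$. By symmetry the convergence in $m$ is uniform in $n$. So the double sequence is strongly Cauchy. The same argument applies to the adjoints, hence the limit is unitary. Interlacing two approximating sequences shows that it depends only on the $\ell_i$ and $\bar\ell_i$.
\end{proof}

Lemmas \ref{mosco} and \ref{cont} give the existence of $\SR(O)$. It lies in $\CB(O)$, because $e^{isx_{kl}}$ is a generator of $\CB(O)$ times an element of $\CA(I)\ot\CA(J)$.

The concatenation of $t^{(n)}(I_1)$ and $t^{(n)}(I_2)$ is a word. Its charges converge to those of $I$, since $\oplus$ is continuous by Lemma \ref{sum}(i). For this word (i) holds before the limit, by \eqref{rows}. Similarly, conjugating $t^{(n)}(I)$ by $U(\ga)$ gives words whose charges converge to those of $\ga I$, and conjugating by a unitary in $\CW(I)$ does not change the limiting charges. So (ii) and (iii) also follow from Lemma \ref{cont}.

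For (iv), reduce the second word and write the lattice operator as $g_1\cdots g_L$ with $L\le N$. Here $g_l$ is a function of $X_l=\SE_{j_l}(t^{(n)}(I))\ot e^{2\pi b\bar t_l}$. Let $\SX_j^{(n)}$ be the lattice version of $\SX_j$. Lemma \ref{sum}(iii) gives $\|X_l\psi\|\le\|\SX^{(n)}_{j_l}\psi\|$, and $\sum_lX_l\psi=\sum_j\SX_j^{(n)}\psi$. Now
\[
g_1\cdots g_L-1=\sum_l(g_l-1)+\sum_l(g_1\cdots g_{l-1}-1)(g_l-1).
\]
By \eqref{gexp}, the matrix element of the first sum minus $i\kappa\sum X_l$, and that of the second sum, are bounded by $C\sum_{l,l'}\|X_{l'}\psi'\|\|X_l\psi\|$. Finally $\SX_j^{(n)}\psi\to\SX_j\psi$ by \eqref{wstar}. \qed

\subsection{Proof of Theorem \ref{T2}: The spectrum}
Cut one period of $u$ into intervals $I_1<\dots<I_{N+1}$, and one period of $v$ into $J_1<J_2$.

\begin{lem}\label{model}
$\CH$ is a subspace of a finite direct sum of representations as in Proposition \ref{fin}, in which the words consist of pieces indexed by the $I_a$ and $J_c$. The embedding intertwines $\spp$, and it intertwines $\SR(I_a\times J_c)$ with the R-operator of the corresponding pieces.
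\end{lem}
\begin{proof}
For $n\ge N$ reduce each $t^{(n)}(I_a)$ and $t^{(n)}(J_c)$ to a fixed reduced expression for the longest element. By Lemma \ref{deg} the concatenations are words. We obtain operators $x_{kl}^{(n)}$ on $\CH$ whose number, linear relations and commutators do not depend on $n$.

Embed $\CH$ by constant sequences into its ultrapower with respect to $n$. Let $y=(y^{(n)})$ be a sequence of self-adjoint operators. The spectral projections of the $y^{(n)}$ for $(-\infty,M]$ define a projection on the ultrapower. Denote its limits for $M\to\pm\infty$ by $P_\pm(y)$. We say that $y$ is \emph{bounded above} on the range of $P_+(y)$, is $-\infty$ on the range of $P_-(y)$, and is \emph{finite} on the range of $P_+(y)-P_-(y)$. Where $y$ is finite, the bounded continuous functions of the $y^{(n)}$ induce the functional calculus of a self-adjoint operator.

Let $y,y'$ be fixed linear combinations of $\spp$ and the $x_{kl}^{(n)}$. Then $e^{iy'}$ commutes with $P_\pm(y)$, since it shifts $y$ by a constant. The projections $P_\pm(y)$ and $P_\pm(y')$ also commute. Indeed, they are limits of smooth steps of widths $M,M'\to\infty$, whose commutator has norm $O(1/MM')$. We shall also use the following fact.

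\smallskip
\noindent$(*)$ If $y_1,\dots,y_s$ are bounded above on a vector $\psi$, so is their sum. If in addition one of them is $-\infty$, so is the sum. If all of them are $-\infty$, so is the logarithm of the form sum of the $e^{2\pi by_j}$.

\smallskip
To see this, let $F(y)=\pi^{-1/2}\int_y^\infty e^{-z^2}dz$ and approximate $\psi$ by $\prod_jF(y_j-M_j)\psi$. Here $M_j$ can be taken arbitrarily negative if $y_j$ is $-\infty$. Commuting an exponential through $F$ shifts its argument by an imaginary constant. So for $c_j\ge0$ the operator $e^{\sum c_jy_j}\prod_jF(y_j-M_j)$ has norm at most $Ce^{\sum c_jM_j}$, with $C$ independent of $n$ and the $M_j$. Chebyshev's inequality gives $(*)$.

Restrict to the subspace where $\spp$ is finite and all $x_{kl}$ are bounded above. It contains $\CH$: the form sum of the $e^{2\pi bx_{kl}}$ of colour $i$ in $I_a\times J_c$ converges to an injective self-adjoint operator, by Lemma \ref{mosco}. Decompose this subspace according to which $x_{kl}$ are finite and which are $-\infty$. If all $x_{kl}$ of some colour in some rectangle $I_a\times J_c$ are $-\infty$, then the summand is orthogonal to $\CH$, by $(*)$ and injectivity. We discard such summands.

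Consider one of the remaining summands. If $x_{kl}$ and $x_{k'l'}$ are finite and of the same colour, then so are $x_{kl'}$ and $x_{k'l}$. This follows from $(*)$ and $x_{kl}+x_{k'l'}=x_{kl'}+x_{k'l}$. Hence the finite $x_{kl}$ are exactly those of a pair of subwords, and each piece of these subwords contains all colours. Together with $\spp$ they form a strongly continuous Weyl representation. The other factors $g(x_{kl}^{(n)})$ induce the identity. Since the lattice R-operators converge strongly on $\CH$, the lemma follows.
\end{proof}

Let $\Si_0$ be the past boundary of the square formed by the two periods. On the cylinder its future boundary is $\Si_0+(2\pi,0)$. Let $\SR$ be the ordered product of the $\SR(I_a\times J_c)$ and put $\SD=\SD_0\SR^*$. The translation by $(2\pi,0)$ is implemented in the free theory by $e^{\pi i\spp^2}=\SD_0^{-1}$. Therefore
\[
\SR\big(\Si_0,\Si_0+(2\pi n,0)\big)=(\SR\,\SD_0^{-1})^n\,\SD_0^n=\SD^{-n}\SD_0^n .
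\]
The subspace $\CH$ in Lemma \ref{model} reduces $\SD$ and $\spp$. By Proposition \ref{fin}, these operators converge on $\CH_-$ to a unitary $\Omega_{\Si_0}$ onto $\CH$.

Every rectangle $O$ is one of the $I_a\times J_c$ for a suitable choice of the intervals. The last statement of Proposition \ref{fin} thus gives $\SD_0^{-n}\SR(O)\SD_0^n\to1$ on $\CH_-$. Hence the limit does not depend on $\Si'$, and $\Omega_\Si=\SR(\Si,\Si_0)\Omega_{\Si_0}$. This proves (i).

The transformation $\Gamma$ commutes with the translation by $(2\pi,0)$, and $U_0(\Gamma)$ preserves $\CH_-$. So Theorem \ref{T1}(ii) gives $U_0(\Gamma)\Omega_\Si=\Omega_{\Gamma\Si}U_0(\Gamma)$. Multiplication by $\SR(\Si,\Gamma\Si)$ yields the first claim of (ii). For the second, take $\Si'=\Si$ and a grid that contains $I$ as one of its intervals. Each cell then commutes with $\CW(I)\ot1$, by Theorem \ref{T1}(iii) or by locality. \qed

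\subsection{Proof of Theorem \ref{T3}}
Let $\fv$ be the form of $\sum_i\SV_i$, and let $F$ be the cutoff function of the Appendix. For $\psi$ in the domain of $\SH$ put $\psi_s=e^{-is\SH}\psi$. Let $\eta$ be an eigenvector of $\mathsf N$ with eigenvalue $\lambda$. By H\"older's inequality, $M_i^{\pm1/2}\eta\in L^2(\mathbb P)$.

\emph{Existence.} Let $\chi=\hat\chi\ot\eta$, where $\hat\chi$ is smooth with compact momentum support in $\CC$, and put $\chi_s=Fe^{-is\SH_0}\chi$. By non-stationary phase, $\chi_s-e^{-is\SH_0}\chi\to0$, and $\|[\SH_0,F]e^{-is\SH_0}\chi\|+\fv(\chi_s)^{1/2}$ is integrable. Hence $|\partial_s\bra\psi_s,\chi_s\ket|$ is at most an integrable function times $\|(1+\SH)^{1/2}\psi\|$. So $(1+\SH)^{-1/2}e^{is\SH}\chi_s$ converges. Since $(1+\SH)^{1/2}e^{is\SH}\chi_s$ is bounded, $e^{is\SH}\chi_s$ converges as well.

\emph{Surjectivity.} The translation $T_a=e^{2\pi ia\spp_\rho}$ preserves the form domain, commutes with $\SH_0$ and multiplies each $\SV_i$ by $e^{2\pi ba}$. Therefore
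\[
\partial_s\bra\psi_s,T_a\psi_s\ket=i(1-e^{2\pi ba})\,\fv(\psi_s,T_a\psi_s).
\]
Integrate over $s$, divide by $a$ and let $a\to0$. This gives the counterpart of \eqref{force},
\[
b\int_0^S\fv(\psi_s)\,ds=\bra\psi,\spp_\rho\psi\ket-\bra\psi_S,\spp_\rho\psi_S\ket .
\]
The right hand side is bounded in $S$ because $\spp^2\le\SH$. In particular we can choose $\tau$ with $\sum_n\fv(\psi_{\tau+\pi n})<\infty$.

The function $u(s)=e^{is\lambda}(1\ot\bra\eta|)\psi_s$ solves $i\partial_su=\spp^2u+\sum_jf_j(s)$ weakly, with $f_j=e^{is\lambda}(1\ot\bra\eta|)\SV_j\psi_s$. The Cauchy-Schwarz inequality in $L^2(\mathbb P)$ gives
\[
\|e^{\pi b\sq_j}u(s)\|+\|e^{-\pi b\sq_j}f_j(s)\|\le C\,\fv(\psi_s)^{1/2}.
\]
The operators $e^{-is\spp^2}G$, $0\le s\le\pi$, are convolutions with Gaussians, uniformly bounded on these weighted spaces. By Duhamel's formula, Lemma \ref{images} applies to $u_n=Gu(\tau+\pi n)$. The bound $\SH_0\le\SH$ provides the analogue of \eqref{tight}. As in Step 3, $e^{is\SH_0}\psi_s$ converges along $s=\tau+\pi n$ to a vector of $\CH_-$. Thus $\psi$ lies in the range of the wave operator, which is closed. \qed

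\appendix
\section{The method of images}
On $L^2(\fh)$ let $\SD_0=e^{-\pi i\spp^2}$, $G=e^{-\spp^2}$ and $\sq_i=(\al_i,\sq)$. Choose a smooth function $\zeta$ with $0\le\zeta\le1$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $F=\prod_i\zeta(\sq_i)$.

\begin{lem}\label{images}
Let $u_n\in L^2(\fh)$ satisfy $u_{n+1}=\SD_0u_n+\sum_if_{n,i}$, where for all $i$
\[
\sum_n\|\omega(\sq_i)^{1/2}u_n\|^2<\infty,\qquad\sum_n\|e^{-\pi b\sq_i}f_{n,i}\|^2<\infty .
\]
Then $\SD_0^{-n}Gu_n$ converges to a vector in the range of $1_\CC(\spp)$.
\end{lem}
\begin{proof}
Let $\Pi$ be the projection onto the functions that are antisymmetric under the Weyl group $\mathfrak W$. Put $v_n=\Pi FGu_n$ and $\sigma_i=e^{-\pi b|\sq_i|}$. Then
\[
v_{n+1}-\SD_0v_n=\Pi\Big([F,\SD_0G]u_n-\SD_0[F,G]u_n+\sum_iFGf_{n,i}\Big).
\]
The operators $G$ and $\SD_0G$ are convolutions with Gaussians, and
\[
|F(q)-F(q')|\le Ce^{C|q-q'|}\sum_i\sigma_i(q)\sigma_i(q').
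\]
So both commutators have the form $\sum_i\sigma_iB_i\sigma_i$ with bounded $B_i$. Moreover $\sigma_i\le\omega(\sq_i)^{1/2}$ and $Fe^{\pi b\sq_i}\le\sigma_i$. It follows that $v_{n+1}-\SD_0v_n$ is a finite sum of terms $\Pi\sigma_ih_n$ and $\SD_0\Pi\sigma_ih_n$ with $\sum_n\|h_n\|^2<\infty$.

Let $\Pi_i$ be the projection onto the functions that are odd under the reflection in $\al_i$. In the direction of $\al_i$ the kernel of $\SD_0^n$ is $(in)^{-1/2}e^{\pi i(z-z')^2/n}$, and its odd part is $O(|n|^{-3/2}|zz'|)$. Hence $\|\sigma_i\Pi_i\SD_0^n\sigma_i\|\le C(1+|n|)^{-3/2}$. Since $\Pi=\Pi\,\Pi_i$, Young's inequality gives, for any finite range of $n$,
\[
\Big\|\sum_n\SD_0^{-n}\Pi\sigma_ih_n\Big\|^2\le\sum_{n,n'}\big|\bra h_{n'},\sigma_i\Pi_i\SD_0^{n'-n}\sigma_ih_n\ket\big|\le C\sum_n\|h_n\|^2 .
\]
So $\SD_0^{-n}v_n$ converges to some $v$.

As $F$ is supported in $\CC$, we have $FGu_n=|\mathfrak W|\,1_\CC(\sq)v_n$. Also $(1-F)Gu_n\to0$, because $1-F\le C\sum_i\omega(\sq_i)^{1/2}$ and $G$ is bounded on the corresponding weighted spaces. Finally $\SD_0^{-n}1_\CC(\sq)\SD_0^n=1_\CC(\spp+\sq/n)$ tends strongly to $1_\CC(\spp)$. Therefore $\SD_0^{-n}Gu_n\to|\mathfrak W|\,1_\CC(\spp)v$.
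\end{proof}

\end{document}
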